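# Nearly polynomial bounds in Bogolyubov's lemma

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ have density $\alpha$ in a finite abelian group, and let $L=\log(1/\alpha)$. We prove that, for every $k\ge2$, the set $kA-kA$ contains a Bohr set of rank $L^{k/(k-1)+o(1)}$. Thus a fixed number of summands gives rank $O(L^{1+\varepsilon})$. The best previous exponents were $3$ in general groups and $2$ in groups of bounded exponent. The Bohr set consists of $\ell^1$ almost-periods of the $k$-fold convolution, and for this stronger conclusion the exponent $k/(k-1)$ is optimal for every $k$. The proof uses only elementary entropy inequalities and Parseval's identity.

## 1. Introduction

Let $G$ be a finite abelian group. For $\Lambda\subseteq\widehat G$ and $0<\rho\le1$, put
$$\|x\|_\Lambda=\max_{\gamma\in\Lambda}|1-\gamma(x)|,\qquad B(\Lambda,\rho)=\{x:\|x\|_\Lambda\le\rho\},$$
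with $\|x\|_\emptyset=0$. The set $B(\Lambda,\rho)$ is a Bohr set of rank $|\Lambda|$ and radius $\rho$. In $\mathbb F_p^n$ it contains a subspace of codimension at most $|\Lambda|$.

Let $A\subseteq G$ have density $\alpha>0$, and put $L=\max(3,\log(1/\alpha))$. Bogolyubov's lemma says that $2A-2A$ contains a Bohr set of rank at most $\alpha^{-2}$. Chang [1] used her theorem on large Fourier coefficients to reduce the rank to $O(\alpha^{-1}L)$. Shkredov [13, Proposition 4.10] applied his theorem on the additive structure of those coefficients to improve her radius.

The *polynomial Bogolyubov conjecture*, usually stated in $\mathbb F_2^n$, predicts rank $O(L)$ inside $kA-kA$ for some fixed $k$. The following results were known.

- Sanders [12] obtained rank $O(L^4)$ in $2A-2A$, using the method of Croot and Sisask [2].
- Fei [3], and independently Hosseini, Kelley and Lovett [6], improved this to $O(L^3)$. This was the best bound in general groups, including $\mathbb Z/N\mathbb Z$, for any fixed number of summands.
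- In $\mathbb F_2^n$, codimension $O(L^2)$ was obtained in $8A$ by Hosseini, Kelley and Lovett [6], and in $6A-6A$ by Polcyn, Reiher and Schoen [9]. Both arguments need bounded exponent.
- In groups of bounded exponent, the work of Gowers, Green, Manners and Tao [4, 5] gives the conjectured bound if the number of summands may grow like a power of $L$.

Our main result is the following.

**Theorem 1.** For each $\varepsilon\in(0,1]$ there is a constant $C$ with the following property. Let $G$ be a finite abelian group, let $k\ge2$ and $L\ge3$, and put
$$Q=\exp\big(C\sqrt{\log L}\,\log\log L\big)=L^{o(1)}.$$
Let $X_1,\dots,X_k$ be independent $G$-valued random variables with $\mathbb P(X_j=x)\le e^L/|G|$ for all $j$ and $x$. Let $\mu$ be the law of their sum. Then the set
$$\Big\{v\in G:\ \sum_x|\mu(x+v)-\mu(x)|\le\varepsilon\Big\}$$
contains

**(a)** a Bohr set of rank at most $L^{1+1/(k-1)}Q$ and radius at least $\exp(-L^{1/(k-1)}Q)$;

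**(b)** a Bohr set whose rank and reciprocal radius are both at most $L^{1+2/(k-1)}Q$.

The exponent of the rank in (a) is optimal for every $k$. Indeed, [6, Theorem 4] gives sets in $\mathbb F_2^n$ for which every subspace of such almost-periods has codimension $\Omega_k(L^{k/(k-1)})$.

**Corollary 2.** For every $k\ge2$, the set $kA-kA$ contains Bohr sets as in (a) and (b). Each of their elements has at least $|A|^{2k}/(4|G|)$ representations in $kA-kA$. In particular, if $G=\mathbb F_p^n$, then $kA-kA$ contains a subspace of codimension at most $L^{k/(k-1)+o(1)}$, uniformly in $p$.

The exponents for $2A-2A$, $3A-3A$ and $4A-4A$ are therefore $2$, $3/2$ and $4/3$. For $2A-2A$, the case studied by Chang and Shkredov, we can also keep the radius polynomial.

**Corollary 3.** The set $2A-2A$ contains a Bohr set of rank at most $L^{2+o(1)}$ and radius at least $L^{-2-o(1)}$.

Schoen had sought rank $O(L^2)$ and radius $\Omega(L^{-2})$ in $3A-3A$, a problem recorded as open in [9]. Corollary 3 attains these bounds up to the $o(1)$, with fewer summands.

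**Corollary 4.** Fix $k\ge2$. If $A\subset\mathbb Z$ is finite and nonempty and $|A+A|\le K|A|$, then $kA-kA$ contains a proper generalized arithmetic progression $P$ with
$$\dim P\le(\log K)^{\frac{k}{k-1}+o(1)},\qquad |P|\ge\exp\big(-(\log K)^{\frac{k+1}{k-1}+o(1)}\big)|A|,$$
where $o(1)\to0$ as $K\to\infty$.

Raghavan [10] obtained the exponent $1+\varepsilon$ in the covering form of Freiman's theorem. Corollary 4 gives that exponent in the stronger form where the progression lies inside a bounded sumset of $A$.

We do not prove the polynomial Bogolyubov conjecture itself. By the lower bound in [6], it cannot follow from an almost-periodicity statement of the form of Theorem 1.

**Method.** We bound the entropy $H(Y+X)$ from below in three steps.

1. Section 3 replaces the single summand $X$ by a randomly chosen sum of $L^{o(1)}$ independent summands. Their expected entropy defect is only $L^{o(1)}$ times that of $X$.
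2. Section 4 shows that a sum of this many summands has extremely accurate almost-periods.
3. Section 5 converts these almost-periods into a Bohr set.

Section 6 combines the steps. Each new summand divides the error in almost-periodicity by $M$, at a cost of $ML^{1+o(1)}$ in rank.

The two central inequalities use conditionally independent copies, in the manner of Zhang and Yeung [15]. Conditioning on sums and differences is central in [4]. The resampled difference in Section 3 is the two-sample Croot–Sisask distribution as formulated in [3]. Section 4 was inspired by the second-order cancellations in [9, Proposition 4.1] and [6, Section 4]. We give a Shannon-entropy version that can be iterated and needs no torsion. Section 5 is a local form of Chang's lemma, proved by an entropy argument in the spirit of Lee [8].

## 2. Preliminaries

Logarithms are natural, and all random variables take finitely many values. For a function $f$ on $G$, write $f_v(x)=f(x-v)$. Norms use counting measure unless stated otherwise. Pigeonholing the values of the characters into arcs gives
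$$|B(\Lambda,\rho)|\ge(\rho/8)^{|\Lambda|}|G|.\tag{1}$$

### Sources

A *source* is a $G$-valued random variable $X$ together with a jointly distributed *label* $w$. We write it as $(X\mid w)$, and its entropy is $H(X\mid w)$. An ordinary random variable is a source with a constant label.

Sources are added by taking independent copies and keeping all labels. For a source $T$, the notation $mT$ means the sum of $m$ independent copies. A *refinement* of a source is obtained by enlarging its label. If $T'$ refines $T$, then $H(W+T')\le H(W+T)$ for every source $W$.

For sources $W$ and $T$, define
$$\psi(W,T)=H(W+T)-H(W).$$
This is the mutual information between $T$ and $W+T$, conditional on the labels. It is therefore nonnegative, and data processing gives
$$\psi(W+X,T)\le\psi(W,T)\tag{2}$$
for every source $X$.

Call a random variable $Y$ *$L$-flat* if $\mathbb P(Y=x)\le e^L/|G|$ for all $x$. Adding an independent variable preserves this property. An $L$-flat $Y$ satisfies $\psi(Y,T)\le L$ for every $T$.

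We use the following form of Shearer's inequality. Let $X_1,\dots,X_r$ be independent, and let $U$ be any jointly distributed variable. If weights $w_S\ge0$, for $S\subseteq[r]$, satisfy $\sum_{S\ni i}w_S\le1$ for every $i$, then
$$\sum_Sw_S\,I(X_S;U)\le I(X_1,\dots,X_r;U),\tag{3}$$
where $X_S=(X_i)_{i\in S}$. Indeed, independence and the chain rule give
$$I(X_S;U)\le\sum_{i\in S}I(X_i;U\mid X_1,\dots,X_{i-1}).$$

### Defect

A *seminorm* is a symmetric subadditive function $N:G\to[0,\infty)$ with $N(0)=0$. A probability distribution $q$ is *$N$-smooth* if
$$q(x+y)\le e^{N(y)}q(x)\qquad\text{for all }x,y.$$
Define the *defect*
$$D_N(X)=\min\{\mathrm{KL}(X\,\|\,q):q\text{ is }N\text{-smooth}\}.$$
The minimum exists by compactness. The defect of a source is the average of the defects of its conditional laws.

The defect is unchanged by translating or negating $X$, and it does not increase when $N$ increases. The uniform distribution is always smooth, so $D_N(X)\le\log|G|-H(X)$.

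**Lemma 5.** Let $X_1,\dots,X_r$ be independent. Let $a_1,\dots,a_r$ be integers with $a_1=1$, and put $\omega=(X_i-a_iX_1)_{i\le r}$. Then
$$D_{\|a\|_1N}(X_1\mid\omega)\le\sum_iD_N(X_i).$$
The same holds for independent sources if all their labels are kept.

*Proof.* Let $q_i$ attain $D_N(X_i)$. The pair $(X_1,\omega)$ carries the same information as $(X_1,\dots,X_r)$. Under $q_1\otimes\dots\otimes q_r$, the conditional law of the first coordinate given $\omega$ is
$$q_\omega(x)\ \propto\ \prod_iq_i(a_ix+\omega_i).$$
This law is $\|a\|_1N$-smooth. The chain rule for relative entropy gives
$$\mathbb E_\omega\,\mathrm{KL}\big((X_1\mid\omega)\,\|\,q_\omega\big)\le\sum_i\mathrm{KL}(X_i\,\|\,q_i).$$
For sources, fix the labels and then average. ∎

## 3. Splitting a summand

For a tuple $\mathcal X=(X_1,\dots,X_n)$ of independent variables, write
$$\Sigma\mathcal X=\sum_iX_i,\qquad \overline D_N(\mathcal X)=\frac1n\sum_iD_N(X_i).$$
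By a *random tuple* we mean a random choice of the laws in such a tuple.

**Lemma 6.** For every $n$-tuple $\mathcal X$ there are a random $n$-tuple $\mathcal X^+$ and a random $2n$-tuple $\mathcal X^-$ such that, for all $Y$ and $N$,
$$\psi(Y,\Sigma\mathcal X)\ge\tfrac12\,\mathbb E\,\psi(Y,\Sigma\mathcal X^+)+\tfrac12\,\mathbb E\,\psi(Y,\Sigma\mathcal X^-)\tag{4}$$
and
$$\mathbb E\,\overline D_{2N}(\mathcal X^\pm)\le2\,\overline D_N(\mathcal X).\tag{5}$$

*Proof.* Take an independent copy $(\widetilde X_i)$ of the tuple, and put
$$S=\sum_iX_i,\qquad\widetilde S=\sum_i\widetilde X_i,\qquad\omega_i=\widetilde X_i-X_i,\qquad\sigma=\widetilde S-S.$$
Let primes denote a conditionally independent copy of all these variables given $\sigma$. Take $Y$ independent of everything, and put $U=Y+S-S'$.

Since $\widetilde S'-S'=\sigma$, we have $U+S'=Y+S$ and $U+\widetilde S'=Y+\widetilde S$. Hence both $I(U;S')$ and $I(U;\widetilde S')$ are at least $H(U)-H(Y+S)$.

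On the other hand, conditional independence gives
$$I(U;S',\widetilde S')=H(U)-H(Y+S\mid\sigma).$$
The variables $S'$ and $\widetilde S'$ are independent, so (3) applies to them and yields
$$H(Y+S\mid\sigma)+H(Y+S-S')\le2H(Y+S).$$

Condition the first term further on $(\omega_i)$, and the second on $(\omega_i)$ and $(\omega_i')$. Neither term increases, and in each case the summands are conditionally independent.

Let $\mathcal X^+$ consist of the conditional laws of $X_i$ given $\omega_i$. Let $\mathcal X^-$ consist of these together with the conditional laws of $-X_i'$ given $\omega_i'$. Then (4) holds. Since $\omega_i'$ has the same law as $\omega_i$, inequality (5) follows from Lemma 5 with $a=(1,1)$. ∎

## 4. Improving almost-periods

We need a short list of integers with sum $1$ that is almost perfectly covered by its zero-sum sublists.

**Lemma 7.** Let $b\ge1$ be an integer and let $r=4b+5$. There are integers $a_1,\dots,a_r$ with
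$$a_1=1,\qquad\sum_ia_i=1,\qquad\|a\|_1\le2^{b+3},$$
and weights $w_S\ge0$, supported on sets with $\sum_{i\in S}a_i=0$, such that
$$\sum_{S\ni i}w_S\le1\quad\text{for all }i,\qquad\sum_Sw_S|S|=r-2^{-b}.$$

*Proof.* Take two copies of each of $\pm2^j$ for $0\le j\le b$, and one further copy of $1$. Assign total weights to zero-sum patterns as follows.

| Pattern | Range | Total weight |
|---|---|---|
| $\{1,-1\}$ | | $2$ |
| $\{2^j,-2^j\}$ | $1\le j\le b$ | $2-2^{-j}$ |
| $\{2^j,2^j,-2^{j+1}\}$ | $0\le j<b$ | $2^{-j-1}$ |

Divide each total equally among the index sets with that pattern. Indices with the same value are then covered equally. Each value is used with total weight equal to its multiplicity, except $2^b$, which is used with weight $2-2^{-b}$. ∎

Fix this list. Given a source $T$, take independent copies $(X_i\mid z_i)$ for $1\le i\le r$. Put $\omega=(X_i-a_iX_1)_{i\le r}$ and define
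$$T^*=(X_1\mid\omega,z_1,\dots,z_r).$$
This source refines $T$, and Lemma 5 gives
$$D_{2^{b+3}N}(T^*)\le r\,D_N(T).\tag{6}$$

**Lemma 8.** Let $m=r^22^b$. For all sources $W$ and $T$,
$$\psi(W+mT,\,T^*)\le2^{1-b}\,\psi(W,T).$$

Thus the error falls exponentially in $b$, while by (6) the defect grows only linearly.

*Proof.* Put $h(j)=H(W+jT)$ and $\Delta_j=h(j+1)-h(j)$. By (2), the $\Delta_j$ are nonnegative and nonincreasing. We first show that
$$\psi(W,T^*)\le r(\Delta_0-\Delta_r)+2^{-b}\Delta_r.\tag{7}$$
In proving (7), we condition throughout on the labels of $W$ and of the $r$ copies of $T$.

Let $U=W+X_1+\dots+X_r$. Since $\sum_i a_i=1$, the variable $\sum_iX_i-X_1$ is a function of $\omega$. Hence
$$H(W+T^*)=H(U\mid\omega)=h(r)-I(\omega;U).\tag{8}$$

Let $X'=(X_1',\dots,X_r')$ be a copy of $(X_1,\dots,X_r)$ that is conditionally independent of everything else given $\omega$. Its coordinates are independent. Since $X'$ determines $\omega$, we have $I(X';U)=I(\omega;U)$.

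If $\sum_{i\in S}a_i=0$, then $\sum_{i\in S}X_i$ is a function of $\omega$, and so it equals $\sum_{i\in S}X_i'$. Therefore
$$I(X_S';U)\ge I\Big(\sum_{i\in S}X_i\,;U\Big)=h(r)-h(r-|S|)\ge|S|\,\Delta_r.$$
Applying (3) to $X'$ with the weights of Lemma 7 gives
$$I(\omega;U)\ge(r-2^{-b})\Delta_r.$$
Together with (8) and the bound $h(r)-h(0)\le r\Delta_0$, this proves (7).

By telescoping, some integer $0\le j<r2^b$ satisfies
$$\Delta_{jr}-\Delta_{(j+1)r}\le\frac{\Delta_0}{r2^b}.$$
Apply (7) with $W+jrT$ in place of $W$. This gives $\psi(W+jrT,T^*)\le2^{1-b}\Delta_0$. Since $jr\le m$, inequality (2) completes the proof. ∎

## 5. From almost-periods to Bohr sets

For a multiset $\Gamma$ of characters, put
$$N_\Gamma(v)=N(v)+\sum_{\gamma\in\Gamma}|1-\gamma(v)|.$$

**Lemma 9.** For every random variable $T$ and seminorm $N$, there is a multiset $\Gamma$ with $|\Gamma|\le32D_N(T)$ such that the following holds. For every random variable $W$, with law $p$, and every $v\in G$,
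$$\|\sqrt{p_v}-\sqrt p\|_2\le8N_\Gamma(v)+3\sqrt{\psi(W,T)}.$$

*Proof.* Choose $\Gamma$ to minimize $D_{N_\Gamma}(T)+|\Gamma|/32$. Comparison with the empty multiset gives $|\Gamma|\le32D_N(T)$. Let $q$ attain $D_{N_\Gamma}(T)$.

We claim that $|\mathbb E\gamma(T)-\mathbb E_q\gamma|\le1/4$ for every character $\gamma$. Suppose not. Then for some complex $z$ with $|z|=1/4$, the function $g=\operatorname{Re}(z\gamma)$ satisfies $\mathbb Eg(T)-\mathbb E_qg>1/16$. The distribution $q'\propto qe^g$ is smooth for the seminorm obtained by adding $\gamma$ to $\Gamma$. Hoeffding's lemma gives $\log\mathbb E_qe^g\le\mathbb E_qg+1/32$, so
$$\mathrm{KL}(T\,\|\,q)-\mathrm{KL}(T\,\|\,q')=\mathbb Eg(T)-\log\mathbb E_qe^g>1/32.$$
This contradicts the choice of $\Gamma$.

Let $\mathcal S=\{\gamma:|\mathbb E\gamma(T)|\ge1/2\}$. For $\gamma\in\mathcal S$, the claim and the smoothness of $q$ give
$$\tfrac14|1-\gamma(v)|\le|1-\gamma(v)|\,|\mathbb E_q\gamma|\le\|q_v-q\|_1\le2N_\Gamma(v).$$

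Put $f=\sqrt p$, and normalize the Fourier transform so that $\sum_\gamma|\widehat f(\gamma)|^2=1$. Let $\bar p$ be the law of $W+T$. Since $\mathrm{KL}(p'\,\|\,p'')\ge\|\sqrt{p'}-\sqrt{p''}\|_2^2$ for all distributions $p'$ and $p''$,
$$\begin{aligned}\psi(W,T)=\mathbb E\,\mathrm{KL}(p_T\,\|\,\bar p)&\ge\mathbb E\|f_T-\sqrt{\bar p}\|_2^2\\&\ge\mathbb E\|f_T-\mathbb Ef_T\|_2^2=\sum_\gamma|\widehat f(\gamma)|^2\big(1-|\mathbb E\gamma(T)|^2\big).\end{aligned}$$
Thus $\sum_{\gamma\notin\mathcal S}|\widehat f(\gamma)|^2\le\frac43\psi(W,T)$. Parseval's identity now gives
$$\|f_v-f\|_2^2\le64N_\Gamma(v)^2+\tfrac{16}3\psi(W,T).\qquad∎$$

**Lemma 10.** Let $L\ge5$, and let $W$ be $L$-flat with law $p$. For every random variable $Z$,
$$\psi(W,Z)\le4L\max_{z\in\operatorname{supp}Z}\|\sqrt{p_z}-\sqrt p\|_2.$$

*Proof.* Let $\bar p$ be the law of $W+Z$. Put $F=\sqrt{|G|p}$, $\overline F=\sqrt{|G|\bar p}$ and $\phi(y)=y^2\log y^2$. Then
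$$\psi(W,Z)=\mathbb E_{x\in G}\big[\phi(F(x))-\phi(\overline F(x))\big].$$
Both $F$ and $\overline F$ take values in $[0,e^{L/2}]$, and on this interval $|\phi'(y)|\le2(L+1)y+2$. Also $\mathbb E_x\max(F,\overline F)^2\le2$. By Cauchy–Schwarz,
$$\psi(W,Z)\le\big(2\sqrt2(L+1)+2\big)\|\sqrt{\bar p}-\sqrt p\|_2\le4L\|\sqrt{\bar p}-\sqrt p\|_2.$$
Finally, $\|\sqrt{\bar p}-\sqrt p\|_2^2$ is convex in $\bar p$, and $\bar p=\mathbb E\,p_Z$. ∎

## 6. Adding one summand

From now on $L$ is sufficiently large and $u=\log L$. We regard a Bohr set $V=B(\Lambda,\rho)$ as carrying its data $(\Lambda,\rho)$. In this section we allow only the radii $1,\frac12,\frac14,\dots$. Define
$$c(V)=|\Lambda|+L\log(1/\rho),\qquad\ell(Y,V)=\sup\{\psi(Y,Z):Z\text{ takes values in }V\}.$$
For $\kappa>0$, say that $V$ is *$\kappa$-stable for $Y$* if it minimizes $\ell(Y,V)+\kappa c(V)$ among these Bohr sets. A minimizer exists, because only finitely many have cost below any given bound.

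**Proposition 11.** There is an absolute constant $C_0\ge1$ such that the following holds with $Q_0=\exp(C_0\sqrt u\log u)$. Let $X$ and $Y$ be independent and $L$-flat. Suppose that $V=B(\Lambda,\rho)$ is $\kappa$-stable for $Y$ and that $c(V)\le L^3$. Then
$$\ell\big(Y+X,\,B(\Lambda,\rho/2)\big)\le\kappa LQ_0+L^{-2}.$$

*Proof.* Write $\ell=\ell(Y,V)$, so that $\ell\le L$. Set
$$b=\lceil\sqrt u\,\rceil+1,\qquad r=4b+5,\qquad m=r^22^b,\qquad J=\lceil18\sqrt u\,\rceil,$$
$$s=\lceil\log_2(mJ)\rceil,\qquad n=2^s,\qquad t=\lceil10u\rceil.$$
Then $s=O(\sqrt u)$, and for large $L$ we have
$$2^{(1-b)J}\le L^{-12},\qquad2^{-t}(t+1)^s\le L^{-5},\qquad r^Jn\binom ts\le\exp\big(O(\sqrt u\log u)\big).\tag{9}$$
Define the seminorms
$$N_0=\frac{L^6}\rho\|\cdot\|_\Lambda,\qquad N_1=2^{t+1}N_0,\qquad N_2=2^{(b+3)J}nN_1.$$
Since $2^{t+1}\le4L^7$, $2^{(b+3)J}\le L^{13}$ and $4n\le L$, we have
$$N_2\le L^{27}\rho^{-1}\|\cdot\|_\Lambda.\tag{10}$$

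**Step 1: sums of $n$ variables.** We show that every $n$-tuple $\mathcal X=(X_1,\dots,X_n)$ satisfies
$$\psi(Y,\Sigma\mathcal X)\ge\ell-\kappa\big(192\,r^Jn\,\overline D_{N_1}(\mathcal X)+34Lu\big)-L^{-3}.\tag{11}$$

Let $T_0=(X_1\mid(X_i-X_1)_{i\le n})$. Up to a translation determined by the label, $T_0$ refines each $X_i$. Define $T_{j+1}=T_j^*$ and
$$W=Y+mT_0+\dots+mT_{J-1}.$$
Every $T_j$ refines $T_0$, and $mJ\le n$. Hence
$$H(W)\le H(Y+nT_0)\le H(Y+\Sigma\mathcal X).\tag{12}$$

Lemma 5 and (6) give $D_{N_2}(T_J)\le r^Jn\overline D_{N_1}(\mathcal X)$. Applying Lemma 8 $J$ times gives
$$\psi(W,T_J)\le2^{(1-b)J}\psi(Y,T_0)\le L^{-11}.$$
By Markov's inequality, we can fix the label of $T_J$ to obtain a random variable $T$ with
$$D_{N_2}(T)\le3r^Jn\overline D_{N_1}(\mathcal X),\qquad\psi(W,T)\le L^{-10}.$$

Let $\Gamma$ be given by Lemma 9 for $T$ and $N_2$, so that $|\Gamma|\le96r^Jn\overline D_{N_1}(\mathcal X)$. Let $\rho'$ be the largest allowed radius not exceeding $\rho L^{-32}/(1+|\Gamma|)$, and put $V'=B(\Lambda\cup\Gamma,\rho')$. By (10), the seminorm $(N_2)_\Gamma$ is at most $L^{-5}$ on $V'$.

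Each conditional law of $W$ is $L$-flat. Apply Lemmas 9 and 10 to each of them, and average using the concavity of the square root. For every $Z$ with values in $V'$, this gives
$$\psi(W,Z)\le4L(8L^{-5}+3L^{-5})\le L^{-3}.$$
Thus $H(Y+Z)\le H(W+Z)\le H(W)+L^{-3}$. With (12), we obtain
$$\ell(Y,V')\le\psi(Y,\Sigma\mathcal X)+L^{-3}.$$

Since $L\log(1+|\Gamma|)\le|\Gamma|+Lu$, we have $c(V')-c(V)\le2|\Gamma|+34Lu$. Stability therefore gives
$$\ell(Y,V')\ge\ell-\kappa(2|\Gamma|+34Lu).$$
This proves (11).

**Step 2: a single variable.** We show that every random variable $X^\circ$ satisfies
$$\psi(Y,X^\circ)\ge\ell-\kappa\Big(192\,r^Jn\binom tsD_{2N_0}(X^\circ)+34Lu\Big)-L^{-2}.\tag{13}$$

Start with the $1$-tuple $(X^\circ)$. At each move, toss an independent fair coin and replace the current tuple $\mathcal X$ by a sample of $\mathcal X^+$ or $\mathcal X^-$ accordingly. Stop at the $s$-th minus move, or after $t$ moves if that comes first.

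Let $\mathcal F$ be the final tuple, and let $\mathcal E$ be the event that $s$ minus moves occurred. On $\mathcal E$, the tuple $\mathcal F$ has length $n$. By (9), $\mathbb P(\mathcal E^c)\le L^{-5}$. Iterating (4), and using $\psi\ge0$, gives
$$\psi(Y,X^\circ)\ge\mathbb E\big[1_{\mathcal E}\,\psi(Y,\Sigma\mathcal F)\big].\tag{14}$$

There are $\binom{j-1}{s-1}$ coin sequences of length $j$ that end with their $s$-th minus, and each has probability $2^{-j}$. Conditional on any one of them, (5) gives
$$\mathbb E\,\overline D_{2^{j+1}N_0}(\mathcal F)\le2^jD_{2N_0}(X^\circ).$$
For $j\le t$ we have $2^{j+1}N_0\le N_1$. The factors $2^{-j}$ and $2^j$ cancel, so
$$\mathbb E\big[1_{\mathcal E}\,\overline D_{N_1}(\mathcal F)\big]\le\sum_{j=s}^t\binom{j-1}{s-1}D_{2N_0}(X^\circ)=\binom tsD_{2N_0}(X^\circ).$$
Substitute (11) into (14) and use $\ell\,\mathbb P(\mathcal E^c)\le L^{-4}$. This proves (13).

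**Step 3: localizing $X$.** The distribution $q\propto e^{-N_0}$ is $N_0$-smooth. We have $|\Lambda|\le L^3$ and $\log(1/\rho)\le L^2$, so (1) gives
$$q\big(G\setminus B(\Lambda,\rho/2)\big)\le\frac{|G|\,e^{-L^6/2}}{|B(\Lambda,\rho/4)|\,e^{-L^6/4}}\le(32/\rho)^{|\Lambda|}e^{-L^6/4}\le\tfrac12.$$
Let $Z_0$ be an independent variable with law $q$ conditioned on $B(\Lambda,\rho/2)$. Then $D_{N_0}(Z_0)\le\log2$.

Put $\omega=Z_0-X$, and let $X_\omega$ have the conditional law of $X$ given $\omega$. Each $X_\omega$ takes values in a translate of $B(\Lambda,\rho/2)$. Lemma 5 gives
$$\mathbb E_\omega D_{2N_0}(X_\omega)\le L+1.\tag{15}$$

Let $Z$ be any independent variable with values in $B(\Lambda,\rho/2)$. Then $X_\omega+Z$ takes values in a translate of $V$, so $H(Y+X_\omega+Z)\le H(Y)+\ell$. Since $Z$ is independent of $\omega$,
$$\begin{aligned}\psi(Y+X,Z)&\le I(Z;Y+X+Z\mid\omega)\\&=\mathbb E_\omega\big[H(Y+X_\omega+Z)-H(Y+X_\omega)\big]\\&\le\ell-\mathbb E_\omega\,\psi(Y,X_\omega).\end{aligned}$$
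Apply (13) to each $X_\omega$. By (15) and (9), the right-hand side is at most $\kappa LQ_0+L^{-2}$, provided $C_0$ is large enough. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** By increasing $L$ and $C$, we may assume that $L$ is large in terms of $\varepsilon$. We may also assume that $k\le\lceil u\rceil+1$. Indeed, at this value of $k$ we have $L^{1/(k-1)}\le e$, and further convolution does not increase $\ell^1$ distances.

Put $S_j=X_1+\dots+X_j$ and
$$R=L^{k/(k-1)}Q_0^2,\qquad\theta=\frac{LQ_0}R=\frac{L^{-1/(k-1)}}{Q_0}\le\frac12.$$
Define $\ell_1=L$ and $\ell_{j+1}=\theta\ell_j+L^{-2}$. We construct Bohr sets $V_1,\dots,V_k$ with
$$\ell(S_j,V_j)\le\ell_j,\qquad c(V_j)\le2(j-1)R.$$

Take $V_1=B(\emptyset,1)=G$. Given $V_j$ with $j<k$, put $\kappa=\ell_j/R$ and choose $V$ to be $\kappa$-stable for $S_j$. Comparison with $V_j$ gives
$$c(V)\le c(V_j)+R\le2kR\le L^3.$$
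Let $V_{j+1}$ be $V$ with its radius halved. Its cost is at most $c(V_j)+2R$. Proposition 11, applied to $Y=S_j$ and $X=X_{j+1}$, gives $\ell(S_{j+1},V_{j+1})\le\ell_{j+1}$.

At the end,
$$\ell_k\le L\theta^{k-1}+2L^{-2}\le Q_0^{-1}+2L^{-2}\le\varepsilon^2/144.$$
For nonzero $v\in V_k$, let $Z$ be uniform on $\{0,v\}$. Pinsker's inequality gives
$$\tfrac18\|\mu_v-\mu\|_1^2\le\psi(S_k,Z)\le\ell_k,$$
so $\|\mu_v-\mu\|_1\le\varepsilon$. Writing $V_k=B(\Lambda,\rho)$, we have $|\Lambda|\le2kR$ and $\log(1/\rho)\le2kR/L$. This proves (a).

For (b), apply Lemma 9 with $N=0$, with $T$ uniform on $V_k$, and with $W=S_k$. By (1),
$$|\Gamma|\le32|\Lambda|\log(8/\rho)=O(k^2R^2/L).$$
For $v\in B\big(\Gamma,\varepsilon/(32|\Gamma|+1)\big)$, Cauchy–Schwarz gives
$$\|\mu_v-\mu\|_1\le2\|\sqrt{\mu_v}-\sqrt\mu\|_2\le\varepsilon/2+6\sqrt{\ell_k}\le\varepsilon.$$
This proves (b). ∎

**Proof of Corollary 2.** Take each $X_j$ uniform on $A$, and take $\varepsilon=1$. If $\|\mu_v-\mu\|_1\le1$, then $\sum_x\min(\mu(x),\mu_v(x))\ge1/2$. Hence
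$$\sum_x\mu(x)\mu_v(x)\ge\sum_x\min(\mu(x),\mu_v(x))^2\ge\frac1{4|G|}.$$
The left side is $|A|^{-2k}$ times the number of representations of $v$ in $kA-kA$. ∎

**Proof of Corollary 3.** We use the Croot–Sisask lemma [2] in the following form; see [3, §2.2.1]. Let $g:G\to[0,1]$ and put $f(x)=\mathbb E_{a\in A}g(x+a)$. For every even integer $q\ge2$ and every integer $M\ge1$, there is a set $T$ of density at least $\alpha^M/2$ such that
$$\|f_v-f\|_{L^q}\le4\sqrt{2q/M}\qquad(v\in T).$$
Here $L^q$ uses the uniform probability measure.

Take $g=1_{A+A}$, $q=2\lceil L\rceil$, $k=\lceil\log L\rceil+1$ and $M=512k^2q$. By the triangle inequality, $\|f_v-f\|_{L^q}\le1/2$ for all $v\in kT-kT$.

If $v\notin2A-2A$, then $f=1$ and $f_v=0$ on $A$, so $\|f_v-f\|_{L^q}\ge\alpha^{1/q}>1/2$. Therefore $kT-kT\subseteq2A-2A$.

The set $T$ has density at least $e^{-L'}$, where $L'=ML+1=O(L^2\log^2L)$. Since $(L')^{2/(k-1)}=O(1)$, Corollary 2 applied to $T$, in the form (b), gives the required Bohr set. ∎

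**Proof of Corollary 4.** We use three standard facts; see [11] and [14, Chapters 4–6].

- The Plünnecke–Ruzsa inequality gives $|hA-hA|\le K^{2h}|A|$.
- If $p>4h|hA-hA|$ is prime, then some $A'\subseteq A$ with $|A'|\ge|A|/h$ is Freiman $h$-isomorphic to a set $A''\subseteq\mathbb Z/p\mathbb Z$.
- A Bohr set of rank $d\ge1$ and radius $\rho$ in $\mathbb Z/p\mathbb Z$ contains a proper progression of dimension at most $d$ and size at least $(\rho/2\pi d)^dp$.

Take $h=4k$, and use Bertrand's postulate to choose such a prime $p\le8hK^{2h}|A|$. Then $p\ge|A|$, and $A''$ has density at least $(2K)^{-O_k(1)}$.

Corollary 2, in the form (a), and the third fact give a proper progression of the stated dimension and size in $kA''-kA''$. The Freiman $4k$-isomorphism induces a Freiman $2$-isomorphism from $kA''-kA''$ to $kA'-kA'$. It carries this progression to a proper progression in $kA-kA$. ∎
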